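# The separation threshold for global convergence of the EM algorithm on Gaussian mixture models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how far apart the centers of a spherical Gaussian mixture in $\mathbb R^d$ must be for the standard EM algorithm to recover the mixture from a random start. The algorithm fits $K$ components, takes its initial means from the data, and never prunes. For a balanced mixture of $M$ Gaussians, we show that $K\asymp M\log M$ components and separation of order $(d\log K)^{1/4}+(\log K)^{1/2}$ suffice. Polynomially many iterations and samples are enough, and the Kullback–Leibler error after $t$ iterations on $n$ samples is of order $t^{-2}+n^{-1}$, up to polynomial factors in the model parameters and logarithms in $n$. Conversely, for every fixed $K$ there is a mixture of four Gaussians with separation of order $d^{1/4}$ on which population EM is stuck for $\exp(\Omega(\sqrt d))$ iterations. The threshold is therefore of order $d^{1/4}$. Previous global guarantees for general mixtures concern gradient EM and require separation at least $\sqrt d$.

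## 1 Introduction

The EM algorithm [7] is the usual way to fit a Gaussian mixture, but most of its theory assumes that the answer is roughly known. Zhao, Li and Sun [24] proved that EM converges on a separated mixture of $M$ Gaussians when every fitted mean starts near its own true center. Such an assumption cannot be dropped when exactly $M$ components are fitted, because a random start then fails with high probability on some mixtures [11]. A natural remedy is to fit more components than the data contain. That this makes EM converge globally has been conjectured; see [25, Section 1].

Recent work settles the matter for *gradient* EM, where the exponent of $d$ in the required separation is $1/2$ [23, 25]. This paper settles it for EM itself, where the exponent turns out to be $1/4$. Above the threshold, randomly initialized EM converges to the true mixture. At a small constant multiple of $d^{1/4}$, it can fail for an exponentially long time, whatever fixed number of components is fitted.

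We first review earlier work. Section 2 defines the algorithm, Section 3 states the results, and Section 4 proves them. Section 5 discusses their scope. Three technical lemmas are proved in the appendices.

### 1.1 Related work

Local convergence of EM was proved for two components in [2] and for $M$ components in [24], under separation $\Omega(\sqrt{\min\{M,d\}})$. Kwon and Caramanis [12] and Segol and Nadler [17] lowered the separation to $\Omega(\sqrt{\log M})$. Global convergence is known for two symmetric components [6, 21].

Dasgupta and Schulman [5] reached separation about $d^{1/4}$ with a different procedure. It runs one EM step from random data points, prunes the fit to exactly $M$ components by a clustering heuristic, and runs one more step. Our analysis of the first step follows theirs. Most of our work concerns the later steps, in which all redundant components are kept.

The closest results are for over-parameterized gradient EM. Xu, Fazel and Du [22] treated data from a single Gaussian. Zhou, Xu, Fazel and Du [25] proved global convergence for general $M$ under separation $\Omega(\sqrt{dK})$. They take small gradient steps in the means, solve for the weights almost exactly at each iteration, and need $\tilde O(\varepsilon^{-2})$ samples for Kullback–Leibler error $\varepsilon$. We borrow their two-stage plan and their use of test functions near the optimum. Zhang et al. [23] then showed that separation $d^{1/2-\epsilon}$ is insufficient when the means take small gradient steps and the weights take EM steps. They also record that global convergence of EM at separation $\sqrt{\log M}$ is open. Local rates for gradient methods are studied in [19], and a related descent method over mixing measures in [20].

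Among other algorithms, spectral projection works at separation about $M^{1/4}$ [18]. Moment methods work at or near $\sqrt{\log M}$ [8, 13], below which polynomially many samples do not suffice [16].

## 2 The EM algorithm on Gaussian mixture models

Let $\phi$ be the standard Gaussian density on $\mathbb R^d$. The observations $X_1,\dots,X_n$ are i.i.d. from
$$p^*=\sum_{j=1}^M\alpha_j\phi_j,\qquad \phi_j(x)=\phi(x-\theta_j),\qquad M\ge2 .$$
Neither the centers $\theta_j$ nor the weights $\alpha_j$ are known. A *fit* $G=(\pi_i,\mu_i)_{i\le K}$ has positive weights summing to one. Its density and responsibilities are
$$p_G(x)=\sum_{i=1}^K\pi_i\phi(x-\mu_i),\qquad w_i(x)=\frac{\pi_i\phi(x-\mu_i)}{p_G(x)} .$$
One EM step replaces $G$ by $G^+$, where
$$\pi_i^+=\hat{\mathbb E}\,w_i(X),\qquad \mu_i^+=\frac{\hat{\mathbb E}[w_i(X)X]}{\hat{\mathbb E}\,w_i(X)} .$$
In *sample EM*, $\hat{\mathbb E}$ is the average over the observations. In *population EM*, it is the expectation $\mathbb E$ under $p^*$. We write $G^t$ for the iterates. *Random initialization* means $\pi_i^0=1/K$ and $\mu_i^0=X_i$ for $i\le K$.

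**Notation.** Put $R_{jl}=\|\theta_j-\theta_l\|$, and let $R_{\min}$ and $R_{\max}$ be the smallest and largest of these over $j\ne l$. Put $\kappa=\min_j\alpha_j$ and $\Gamma=2dK/\kappa$. The letters $c,C,C_0,\dots$ denote positive universal constants unless stated otherwise.

The loss is $F(G)=\mathrm{KL}(p^*\|p_G)$. With $J_j=\{i:\|\mu_i-\theta_j\|\le1\}$, the parameter error is
$$\mathcal E(G)=\sum_i\pi_i\min\{1,\min_j\|\mu_i-\theta_j\|^2\}+\sum_j\Big|\sum_{i\in J_j}\pi_i-\alpha_j\Big|+\sum_j\Big\|\sum_{i\in J_j}\pi_i(\mu_i-\theta_j)\Big\| .$$
The *cost* of component $i$ for center $j$ is
$$\sigma_{ij}(G)=\tfrac12\|\mu_i-\theta_j\|^2+\log(1/\pi_i).$$
We say that $G$ *covers at level $B$* if every center has a component of cost at most $B$.

## 3 Statement of the main results

We begin with the population algorithm.

**Theorem 3.1.** *Let $\delta\in(0,\frac12)$ and $L=\log\frac{K}{\kappa\delta}$. Suppose*
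$$K\ge\frac1\kappa\log\frac M\delta,\qquad R_{\min}\ge C_0\big((dL)^{1/4}+L^{1/2}\big).\tag{1}$$
*With probability at least $1-2\delta$, randomly initialized population EM satisfies*
$$F(G^t)\le\frac{Cd^6}{\kappa^2t^2},\qquad \mathcal E(G^t)\le\frac{Cd^4}{\kappa t}\qquad\text{for all }t\ge\Gamma^{C_1}.$$

There is no upper bound on $R_{\max}$ and no condition on the arrangement of the centers. In particular, for large $d$, EM solves the instances of [23] on which gradient EM fails.

The next theorem concerns the algorithm as it is run, with the same observations used for the initialization and for every step.

**Theorem 3.2.** *Assume (1), and put*
$$\rho=R_{\max}+\sqrt d+\sqrt{2\log(n/\delta)},\qquad \tau=\frac{C_2(Kd)^2\rho^2\log(n/\delta)}{\sqrt n}.$$
*Suppose $\tau\le\Gamma^{-C_3}$. With probability at least $1-4\delta$, randomly initialized sample EM satisfies*
$$F(G^t)\le C\Big(\frac{d^6}{\kappa^2t^2}+\tau^2\Big),\qquad \mathcal E(G^t)\le C\Big(\frac{d^4}{\kappa t}+d\tau\Big)\qquad\text{for all }t\ge\Gamma^{C_1}.$$

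Thus $\tilde O(\varepsilon^{-1})$ samples give loss $\varepsilon$. Merging the components near each center estimates its weight and mean at the rate $n^{-1/2}$, up to logarithms.

The order $d^{1/4}$ in (1) cannot be improved.

**Theorem 3.3.** *For every $K\ge4$ there are $c_K>0$ and $d_K$ with the following property. For each $d\ge d_K$, there is an equally weighted mixture of four Gaussians in $\mathbb R^d$ with $R_{\min}\ge c_Kd^{1/4}$ on which randomly initialized population EM fails with probability at least $1-2^{1-K}$. Precisely, with this probability, for all $2\le t\le\exp(c_K\sqrt d)$, two of the centers are at distance at least $R_{\min}/4$ from every fitted mean, and $F(G^t)\ge R_{\min}^2/200$.*

The dependence on $d$ comes entirely from the random start. Once each center has one reasonable component, logarithmic separation is enough, and the other components may lie anywhere.

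**Theorem 3.4.** *Suppose $R_{\min}\ge C_0\sqrt{\log(K/\kappa)}$ and $G^0$ covers at level $R_{\min}^2/1000$. Then population EM satisfies $F(G^t)\le C\min\{d,K\}^6/(\kappa t)^2$ for all $t\ge(K/\kappa)^{C_1}$.*

## 4 Proofs of the main results

### 4.1 Basic inequalities

Let $\mathbb E_j$ denote expectation under $\phi_j$. For a fit $G$, define
$$P_{ij}=\mathbb E_jw_i,\qquad m_{ij}=\frac{\mathbb E_j[w_iX]}{P_{ij}},\qquad g_j(G)=\log\alpha_j+\mathrm{KL}(\phi_j\|p_G).$$
Let $H\ge0$ be the conditional entropy of the true label given $X$. Expanding the definitions gives
$$F(G)=\sum_j\alpha_jg_j(G)+H.\tag{2}$$

Part (b) of the next lemma drives both the upper and the lower bound. It is in the spirit of the three- and four-point inequalities of Csiszár and Tusnády [4].

**Lemma 4.1.** *The following hold for every fit.*

*(a) $\frac12\|m_{ij}-\theta_j\|^2\le\log(1/P_{ij})$. Hence $P_{ij}\|m_{ij}-\theta_j\|\le\sqrt{P_{ij}}$.*

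*(b) $\frac12\|m_{ij}-\theta_j\|^2+\log(1/P_{ij})\le\sigma_{ij}-\mathrm{KL}(\phi_j\|p_G)$. Hence $P_{ij}\ge e^{-\sigma_{ij}}$.*

*(c) Let $b$ be any component, $A=\mu_i-\theta_j$ and $A'=\mu_b-\theta_j$. For $0<s\le1$,*
$$P_{ij}\le\pi_b^{-s}\exp\Big(\frac{s^2}2\|A-A'\|^2-\frac s2\big(\|A\|^2-\|A'\|^2\big)\Big).$$
*Hence $P_{ij}\le\exp(2\sigma_{bj}-\|A\|^2/16)$.*

*Proof.* The density $q=w_i\phi_j/P_{ij}$ has mean $m_{ij}$.

(a) Since $q\le\phi_j/P_{ij}$, Jensen's inequality gives $e^{\langle\lambda,m_{ij}-\theta_j\rangle}\le e^{\|\lambda\|^2/2}/P_{ij}$. Take $\lambda=m_{ij}-\theta_j$.

(b) The function $\log w_i$ is an affine function minus a log-sum-exp of affine functions, so it is concave. Thus $q$ and all its exponential tilts are 1-strongly log-concave. By the Brascamp–Lieb inequality [9], their covariances are at most $I$. It follows that $\log\mathbb E_qe^{\langle\lambda,X-m_{ij}\rangle}\le\|\lambda\|^2/2$. The variational formula for relative entropy, with $\lambda=\theta_j-m_{ij}$, then gives $\mathrm{KL}(\phi_j\|q)\ge\frac12\|m_{ij}-\theta_j\|^2$. On the other hand,
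$$\mathrm{KL}(\phi_j\|q)=\log P_{ij}-\mathbb E_j\log w_i=\log P_{ij}+\sigma_{ij}-\mathrm{KL}(\phi_j\|p_G).$$

(c) Use $w_i\le(w_i/w_b)^s$ and the Gaussian moment generating function. For the last claim, take $s=\frac12$ and use $\|A-A'\|^2\le\frac32\|A\|^2+3\|A'\|^2$. ∎

Put $e(G)=\hat{\mathbb E}\log(p^*/p_G)$. This quantity does not increase along EM. The following lemma, proved in Appendix B, lets us treat the sample and population algorithms together.

**Lemma 4.2.** *Let $\tau\le1$ be as in Theorem 3.2, and let $K\ge M$. With probability at least $1-2\delta$, the following hold for every fit whose means lie in the convex hull of the observations.*

- *(S1) $|(\hat{\mathbb E}-\mathbb E)w_i|\le\tau$ and $\|(\hat{\mathbb E}-\mathbb E)[w_i(X-\theta_j)]\|\le\tau$ for all $i,j$.*
- *(S2) $F/2-2\tau^2\le e\le2F+2\tau^2$.*
- *(S3) If $f(x)=\sum_iw_i(x)(c_i+\langle u_i,x-\mu_i\rangle)$ with all $|c_i|,\|u_i\|\le1$, then $|(\hat{\mathbb E}-\mathbb E)f|\le\tau\big((\int f^2p_G)^{1/2}+\sqrt F\big)+\tau^2$.*

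For population EM these statements hold for all fits with $\tau=0$. From now on we assume them. By (S1) and Lemma 4.1(a),
$$\max\Big\{|\pi_i^+-\alpha_jP_{ij}|,\ \big\|\pi_i^+(\mu_i^+-\theta_j)-\alpha_jP_{ij}(m_{ij}-\theta_j)\big\|\Big\}\le\tau+\lambda_{ij},\tag{3}$$
where
$$\lambda_{ij}=\max_{l\ne j}\big\{P_{il}(1+R_{jl})+\sqrt{P_{il}}\big\}$$
measures how much component $i$ receives from clusters other than $j$.

**Lemma 4.3.** *Let $\zeta>0$ be smaller than a universal constant, and let $h$ be the binary entropy function.*

*(a) If $\tau+\lambda_{ij}\le\zeta$ and $\alpha_jP_{ij}\ge\sqrt\zeta$, then*
$$\sigma_{ij}(G^+)\le\min\Big\{2\log\frac1{\alpha_jP_{ij}},\ \sigma_{ij}(G)-g_j(G)\Big\}+\zeta^{1/3}.$$

*(b) If a set $V$ satisfies $\phi_j(V^c)\le\zeta$ and $p_G(V)\le\alpha_j+y$ with $y\ge0$, then*
$$g_j(G)\ge-y/\alpha_j-\zeta\log(1/\alpha_j)-h(\zeta).$$

*Proof.* (a) Put $v=m_{ij}-\theta_j$, so that $\|v\|^2\le\log(1/\zeta)$ by Lemma 4.1(a). By (3), $\pi_i^+/(\alpha_jP_{ij})$ is within $\sqrt\zeta$ of $1$, and $\|\mu_i^+-\theta_j-v\|\le2\sqrt\zeta(1+\|v\|)$. Hence
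$$\sigma_{ij}(G^+)\le\tfrac12\|v\|^2+\log\frac1{\alpha_jP_{ij}}+C\sqrt\zeta\log\frac1\zeta .$$
Now apply parts (a) and (b) of Lemma 4.1.

(b) Data processing gives $\mathrm{KL}(\phi_j\|p_G)\ge(1-\zeta)\log\frac1{\alpha_j+y}-h(\zeta)$. Use $\log(\alpha_j+y)\le\log\alpha_j+y/\alpha_j$. ∎

### 4.2 Convergence from a covering fit

In Sections 4.2 and 4.3 and in Appendix A, we abbreviate $R_{\min}$ to $R$. We write $V_j$ for the Voronoi cell of $\theta_j$. The next two lemmas are proved in Appendix A.

**Lemma 4.4.** *If $R^2\ge C\log(dM)$, then every fit satisfies $\mathcal E(G)\le Cd\sqrt{F(G)}$.*

**Lemma 4.5.** *There is a threshold $F_0=c\kappa^6/d^{10}$ such that, if $R^2\ge C\log(dM)$ and $144\tau^2\le F(G)\le F_0$, then*
$$e(G)-e(G^+)\ge c\kappa d^{-3}F(G)^{3/2}.$$

**Proposition 4.6.** *Suppose $R^2\ge C_4\log\Gamma$, $\tau\le\Gamma^{-C_3}$, and $G^1$ covers at level $R^2/1000$. Then $F(G^t)\le C(d^6/(\kappa t)^2+\tau^2)$ for all $t\ge\Gamma^{C_1}$.*

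*Proof.* Put $B=3\log\Gamma$. We fix the constants in three stages. First choose $T=\lceil\Gamma^{C}\rceil$ with $16B/T\le F_0$. Next choose $\zeta=\Gamma^{-C'}$ with $C'$ large; in particular $2T\zeta^{1/3}\le B$. Finally take $C_3$ and $C_4$ large relative to $C'$.

**Step 1 (covering persists).** Suppose $G$ covers at level $R^2/1000$. We show that
$$G^+\text{ covers at level }B,\qquad g_j(G^+)\ge-\zeta^{1/3}\ \text{ for all }j.\tag{4}$$
Let $j(i)$ be the index of a center nearest to $\mu_i$. If $j=j(i)$ and $l\ne j$, then $\|\mu_i-\theta_l\|\ge R_{jl}/2$. Lemma 4.1(c) therefore gives $P_{il}\le e^{-R_{jl}^2/100}$. Consequently
$$\tau+\lambda_{i,j(i)}\le\zeta\quad\text{for every }i.\tag{5}$$

Since $\sum_iP_{ij}=1$, the components with $j(i)=j$ satisfy $\sum P_{ij}\ge1-K\zeta\ge\frac12$. One of them has $\alpha_jP_{ij}\ge\kappa/(2K)\ge1/\Gamma$. By Lemma 4.3(a), its new cost is at most $B$.

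Call $i$ *heavy* if $\alpha_{j(i)}P_{i,j(i)}\ge\sqrt\zeta$. We bound $p_{G^+}(V_j)$ by splitting the components into three groups.

- By (3) and (5), the components that are not heavy have total new weight at most $2K\sqrt\zeta$.
- The heavy components with $j(i)=j$ have total new weight at most $\alpha_j+K\zeta$.
- A heavy component with $j(i)\ne j$ has new cost at most $\log(1/\zeta)+1\le R^2/32$. Its new mean is within $R/4$ of $\theta_{j(i)}$, so its Gaussian gives $V_j$ probability at most $e^{-R^2/32}\le\zeta$.

Thus $p_{G^+}(V_j)\le\alpha_j+4K\sqrt\zeta$. Also $\phi_j(V_j^c)\le Me^{-R^2/8}\le\zeta$. Lemma 4.3(b) now proves (4).

Since $B\le R^2/1000$, induction shows that (4) holds for every $G^t$ with $t\ge2$. Fano's inequality also gives $H\le h(\zeta)+\zeta\log M\le\zeta^{1/3}$.

**Step 2 (the loss becomes small).** For each $j$, fix a component $i$ with $\sigma_{ij}(G^2)\le B$, and put $s_j^t=\sigma_{ij}(G^t)$. As long as $s_j^t\le2B$, we have $j(i)=j$, and Lemma 4.1(b) gives $\alpha_jP_{ij}\ge\kappa e^{-2B}\ge\sqrt\zeta$. By (4), (5) and Lemma 4.3(a),
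$$s_j^{t+1}\le s_j^t-g_j(G^t)+\zeta^{1/3}\le s_j^t+2\zeta^{1/3}.$$
Hence $s_j^t\le2B$ for $2\le t\le T+2$. Multiply the first inequality by $\alpha_j$ and sum over $j$ and $t$. Costs are nonnegative, so (2) yields
$$\sum_{t=2}^{T+1}F(G^t)\le B+2T\zeta^{1/3}\le2B .$$
Some $t_0\le T+1$ therefore has $F(G^{t_0})\le F_0/8$. By (S2) and the monotonicity of $e$,
$$F(G^t)\le4F(G^{t_0})+8\tau^2\le F_0\qquad\text{for all }t\ge t_0 .$$

**Step 3 (local convergence).** Write $e_t=e(G^t)$. Suppose $t\ge t_0$ and $e_t>300\tau^2$. Then (S2) gives $F(G^t)\ge\max\{144\tau^2,e_t/3\}$. Lemma 4.5 gives
$$e_{t+1}\le e_t-\beta e_t^{3/2},\qquad \beta=c\kappa/d^3 .$$
So $e_t^{-1/2}$ grows by at least $\beta/2$ per step until $e_t\le300\tau^2$. It follows that
$$e_t\le\max\{300\tau^2,\ 4\beta^{-2}(t-t_0)^{-2}\}\qquad\text{for }t>t_0 .$$
Take $t\ge2T+2$ and apply (S2) once more. ∎

### 4.3 Proofs of Theorems 3.1, 3.2 and 3.4

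Condition (1) implies $R^2\ge C_4\log\Gamma$, because $\log d\le\sqrt d$. By Proposition 4.6 and Lemma 4.4, Theorems 3.1 and 3.2 follow once we show that $G^1$ covers at level $R^2/1000$.

Write $\mu_i^0=\theta_{z_i}+\xi_i$, where $z_i$ is the label and $\xi_i$ is standard Gaussian. With probability at least $1-Me^{-\kappa K}\ge1-\delta$, every label occurs. With probability at least $1-\delta$, standard Gaussian tail bounds give, for all $i$ and $l$,
$$\big|\|\xi_i\|^2-d\big|\le C(\sqrt{dL}+L),\qquad|\langle\xi_i,\theta_{z_i}-\theta_l\rangle|\le C\sqrt L\,R_{z_il}.$$
We work on these two events.

Let $z_i=j$ and $z_b=l\ne j$. At the point $x=\theta_l+\xi$,
$$\log\frac{w_i}{w_b}=\langle\xi,\mu_i^0-\mu_b^0\rangle-\tfrac12\|\mu_i^0-\theta_l\|^2+\tfrac12\|\xi_b\|^2\le\langle\xi,\mu_i^0-\mu_b^0\rangle-\tfrac14R_{jl}^2 .$$
Moreover $\|\mu_i^0-\mu_b^0\|^2\le C(R_{jl}^2+d)$. Splitting according to whether the inner product exceeds $R_{jl}^2/8$, we obtain
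$$P_{il}\le2e^{-cy_{jl}},\qquad y_{jl}=\min\{R_{jl}^2,\ R_{jl}^4/d\}.$$
By (1), $y_{jl}\ge C_0^2L$ and $y_{jl}\ge(R_{jl}/R)^2$. For large $C_0$, it follows that $P_{il}\le1/(2K)$ and $\lambda_{ij}\le10^{-3}R\kappa/K$.

Each $j$ therefore has a component $i$ with $z_i=j$ and $P_{ij}\ge1/(2K)$. Its new weight satisfies
$$\pi_i^1\ge\alpha_jP_{ij}-\tau\ge\tfrac12\alpha_jP_{ij}\ge\frac{\kappa}{4K}.$$
By (3) and Lemma 4.1(a),
$$\|\mu_i^1-\theta_j\|\le2\sqrt{2\log(2K)}+\frac{4K}\kappa(\tau+\lambda_{ij})\le\frac R{50}.$$
Thus $\sigma_{ij}(G^1)\le R^2/5000+\log(4K/\kappa)\le R^2/1000$. This proves Theorems 3.1 and 3.2.

For Theorem 3.4 we reduce the dimension as in [24]. Let $\mathcal A$ be the affine span of the centers and the initial means. Covering forces $K\ge M$, so $\dim\mathcal A\le\min\{d,2K\}$. The responsibilities depend only on the projection of $X$ onto $\mathcal A$, and the orthogonal part of $X$ is independent of that projection and centered. Population EM therefore stays in $\mathcal A$. Its iterates and losses are those of the problem posed in $\mathcal A$. Apply Proposition 4.6 there, with $\tau=0$ and the time index shifted by one. ∎

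### 4.4 Proof of Theorem 3.3

We place one center at the mean of the data, one far to its left, and a close pair far to its right. The first EM step sends every component near the mean. In the second step, only the two extreme components leave, so a single component must fit the pair.

For small constants $\omega,\gamma>0$ chosen below, put $D^2=\omega\sqrt d$ and $\theta_l=D\bar\theta_l$, where
$$\bar\theta_1=0,\qquad\bar\theta_2=-2e_1,\qquad\bar\theta_3=e_1+\gamma e_2,\qquad\bar\theta_4=e_1-\gamma e_2 .$$
Here $e_1,e_2$ are coordinate vectors. All weights are $\frac14$, and $R_{\min}=2\gamma D$. Put $\eta=\omega^{2/3}$. Asymptotic notation refers to $d\to\infty$ with $K,\omega,\gamma$ fixed.

**Step 1 (the first iterate).** For $a\in\mathbb R^K$, let $Q_i(a)$ be the probability that coordinate $i$ of $N(a,I_K)$ is the largest. This function is positive and real analytic. It is unchanged when a constant is added to every coordinate.

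Write $\mu_i^0=\theta_{z_i}+\xi_i$ as before. At $x=\theta_l+\xi$, the responsibilities are the softmax of the numbers
$$\langle\xi,\mu_i^0\rangle-\tfrac12\|\mu_i^0-\theta_l\|^2,\qquad i\le K.$$
As $d\to\infty$, we have $\langle\mu_i^0,\mu_k^0\rangle/d\to\mathbf 1\{i=k\}$ in probability, and
$$\frac{d-\|\mu_i^0-\theta_l\|^2}{2\sqrt d}=\frac{d-\|\xi_i\|^2}{2\sqrt d}-\frac\omega2\|\bar\theta_{z_i}-\bar\theta_l\|^2+o_P(1).$$
The first terms on the right converge in law to a vector $W\sim N(0,\frac12I_K)$, independent of the labels. The numbers in the softmax differ on the scale $\sqrt d$, and ties have probability zero in the limit. Hence, jointly in law,
$$P_{il}\ \Rightarrow\ Q_{il}:=Q_i\Big(W-\frac\omega2\big(\|\bar\theta_{z_k}-\bar\theta_l\|^2\big)_{k\le K}\Big).$$
By Lemma 4.1(a), $P_{il}\|m_{il}-\theta_l\|\le1$. So $1/\pi_i^1=O_P(1)$, and $\mu_i^1/D$ is within $o_P(1)$ of a vector in the $(e_1,e_2)$-plane that converges in law to
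$$y_i=\sum_lQ_{il}\bar\theta_l\Big/\sum_lQ_{il}.$$

We claim that $\omega$ and $\gamma$ can be chosen so that, with probability greater than $1-2^{1-K}$, there are indices $a\ne b$ with
$$\begin{aligned}&\|y_i\|<\eta&&\text{for all }i,\\ &\langle y_a-y_i,\bar\theta_l\rangle>7\eta^2&&\text{for }i\ne a,\ l\in\{3,4\},\\ &\langle y_b-y_i,\bar\theta_2\rangle>7\eta^2&&\text{for }i\ne b.\end{aligned}\tag{6}$$

First take $\gamma=0$. Then $\bar\theta_l=t_le_1$ with $(t_l)=(0,-2,1,1)$. Let $v=(t_{z_k})_{k\le K}$. Since $\sum t_l=0$ and $\sum t_l^2=6$, expanding in $\omega$ gives
$$y_i=\tfrac32\,\omega\,\partial_v\log Q_i(W)\,e_1+O(\omega^2).$$
The vector $v$ is constant with probability $2^{-K}+2\cdot4^{-K}<2^{1-K}$. We show that for every nonconstant $v$, the numbers $\partial_v\log Q_i(W)$ are almost surely distinct.

Otherwise, by analyticity, some ratio $Q_i/Q_k$ with $i\ne k$ is constant along every line of direction $v$. Let $\mathcal C_i=\{x:x_i=\max_mx_m\}$. Gaussian tail asymptotics give $s^{-2}\log Q_i(sx)\to-\frac12\mathrm{dist}(x,\mathcal C_i)^2$ as $s\to\infty$. So
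$$\psi(x)=\mathrm{dist}(x,\mathcal C_i)^2-\mathrm{dist}(x,\mathcal C_k)^2$$
is constant along these lines too. It is also invariant under adding a constant to all coordinates. We test this at points whose unmentioned coordinates are very negative.

- If $v_i\ne v_k$, then $\psi=0$ when $x_i=x_k=0$, and $\psi\neq0$ after a small shift along $v$.
- If $v_i=v_k$, choose $m$ with $v_m\ne v_i$. Modulo constants, a shift along $v$ takes $(x_i,x_k,x_m)=(0,-1,0)$ to $(0,-1,-1)$. This changes $\psi$ from $-\frac23$ to $-\frac12$.

Both cases are contradictions.

Let $a$ and $b$ maximize and minimize $\partial_v\log Q_i(W)$. Since $\eta^2\ll\omega\ll\eta$, the probability of (6) at $\gamma=0$ exceeds $1-2^{1-K}$ for all small $\omega$. Fix such an $\omega$, with $\eta$ below a small universal constant. The conditions (6) are open, so the claim holds for all small $\gamma>0$. Fix such a $\gamma$, also below a small universal constant.

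By the portmanteau theorem, the following holds with probability at least $1-2^{1-K}$ for large $d$: the vectors $y_i:=\mu_i^1/D$ satisfy (6), and $\log(1/\pi_i^1)\le\eta^2D^2/2$ for all $i$. The rest of the proof is deterministic on this event.

**Step 2 (the second iterate).** At $G^1$, every component has $\sigma_{i1}\le\eta^2D^2$, and hence $P_{i1}\ge e^{-\eta^2D^2}$. For $l\in\{3,4\}$ and $i\ne a$, Lemma 4.1(c) with $s=1$ gives
$$P_{il}\le\frac1{\pi_a^1}\exp\big(D^2\langle y_a-y_i,\ y_a-\bar\theta_l\rangle\big)\le e^{-4\eta^2D^2}.$$
The same bound holds for $l=2$ and $i\ne b$.

For $i\notin\{a,b\}$, these bounds give $\pi_i^2\ge e^{-\eta^2D^2}/4$ and $\|\mu_i^2\|\le\|m_{i1}\|+o(1)$. By Lemma 4.1(a), $\sigma_{i1}(G^2)\le3\eta^2D^2$.

Component $a$ receives all but an exponentially small part of clusters 3 and 4, and component $b$ does so for cluster 2. Therefore
$$\mu_a^2=\frac{2De_1}{2+P_{a1}}+O(1),\qquad\mu_b^2=\frac{-2De_1}{1+P_{b1}}+O(1).$$
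So $G^2$ has the following properties.

- **(T1)** $\sigma_{i1}\le4\eta^2D^2$ for all $i\notin\{a,b\}$.
- **(T2)** $\pi_a,\pi_b\ge\frac15$. The means $\mu_a$ and $\mu_b$ are within distance 5 of the segments $[\frac23,1]De_1$ and $[-2,-1]De_1$, respectively.

**Step 3 (the trap).** Suppose $G$ satisfies (T1) and (T2). Apply Lemma 4.1(c) with $s=\frac12$. For $l\in\{3,4\}$, compare each $i\ne a$ with $a$. For $l=2$, compare each $i\ne b$ with $b$. Up to errors $O((\gamma+\eta)D)$, we have $\|A\|\ge D$ and $A'=uA$ for some $u\in[0,\frac12]$. On this range,
$$\tfrac18(1-u)^2-\tfrac14(1-u^2)\le-\tfrac18 .$$
Thus $P_{il}\le e^{-D^2/10}$ in all these cases. Comparing $a$ and $b$ with any third component, the last claim of Lemma 4.1(c) gives $P_{a1},P_{b1}\le e^{-D^2/60}$.

Put $\zeta=e^{-D^2/200}$. The preceding bounds and Lemma 4.1(a) give
$$|\pi_a^+-\tfrac12|\le K\zeta,\quad|\pi_b^+-\tfrac14|\le K\zeta,\quad\|\mu_a^+-De_1\|\le5,\quad\|\mu_b^++2De_1\|\le5 .$$
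In particular (T2) persists. For the slab $V=\{x:|\langle x,e_1\rangle|\le D/2\}$, we have $\phi_1(V^c)\le\zeta$ and $p_{G^+}(V)\le\frac14+3K\zeta$. Lemma 4.3(b) gives $g_1(G^+)\ge-\zeta^{1/3}$.

For $i\notin\{a,b\}$, we have $\lambda_{i1}\le\zeta$ and $P_{i1}/4\ge e^{-4\eta^2D^2}/4\ge\sqrt\zeta$. Lemma 4.3(a) gives
$$\sigma_{i1}(G^+)\le\sigma_{i1}(G)-g_1(G)+\zeta^{1/3}.$$
Since $g_1\ge-\log4$ always, the cost grows by at most $\log4+\zeta^{1/3}$ from $G^2$ to $G^3$. It grows by at most $2\zeta^{1/3}$ at each later step. Starting from $3\eta^2D^2$, it therefore satisfies (T1) for all $2\le t\le\zeta^{-1/3}=\exp(\omega\sqrt d/600)$.

During this time, every mean is at distance at least $\gamma D/2=R_{\min}/4$ from $\theta_3$ and $\theta_4$. For $l\in\{3,4\}$, Jensen's inequality gives
$$\mathrm{KL}(\phi_l\|p_G)\ge-2\log\int\sqrt{\phi_lp_G}\ge-2\log\sum_i\sqrt{\pi_i}\,e^{-\|\mu_i-\theta_l\|^2/8}\ge\frac{R_{\min}^2}{64}-\log K .$$
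By (2), $F(G^t)\ge R_{\min}^2/128-\log(4K)\ge R_{\min}^2/200$ for large $d$. ∎

## 5 Summary and discussion

**Minimum separation.** For fixed $K$ satisfying the first condition in (1), Theorems 3.1 and 3.3 place the worst-case threshold at order $d^{1/4}$. In particular, EM started at random data points does not reach separation $\sqrt{\log M}$ in high dimension. Its advantage over gradient EM comes from the first M-step. An initial mean carries noise of length $\sqrt d$. For any component that receives a sizable share of a cluster, a full M-step reduces this noise to $O(\sqrt{\log K})$.

**Initialization.** Suppose the random initial means are projected onto the affine span of the centers, which principal component analysis identifies in the population. The reduction in Section 4.3 then gives Theorem 3.1 with $d$ replaced by $\min\{d,M\}$. For balanced weights and $K$ polynomial in $M$, separation of order $(M\log M)^{1/4}$ suffices. This closes, for population EM, the gap with spectral methods noted in [24]. Theorem 3.4 shows that any better initialization need only produce a covering fit.

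**Rates and sample size.** We have not optimized the powers of $K$, $d$ and $1/\kappa$. The rate in $t$ is sublinear, in contrast to [24]. Slow convergence is a known effect of redundant components [10].

**Scope of the lower bound.** Theorem 3.3 concerns population EM with this particular initialization, and it shows failure for an exponentially long time rather than forever. Its constant $c_K$ is not explicit. The exact threshold when $K$ grows with $d$ remains open.

## Appendix A: The local analysis

### A.1 Proof of Lemma 4.4

Let $S$ be the first sum in $\mathcal E=\mathcal E(G)$, and let $J_0$ be the set of indices in no $J_j$. Write $v_i=\mu_i-\theta_j$ for $i\in J_j$.

Given functions $\psi_j$ with $|\psi_j|\le2$, put
$$f(x)=\sum_j\mathbf 1_{V_j}(x)\psi_j(x-\theta_j),\qquad \bar f=f*\phi,\qquad \bar\psi_j=\psi_j*\phi .$$
The function $f(\theta_j+\cdot)-\psi_j$ is bounded by 4 and vanishes on $V_j-\theta_j$. For $\|v\|\le R/4$, a draw from $N(\theta_j+v,I)$ leaves $V_j$ with probability at most $Me^{-R^2/32}$. Differentiating the Gaussian density and using Cauchy–Schwarz, we see that $\bar f(\theta_j+v)-\bar\psi_j(v)$ and its directional derivatives of order one and two are at most
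$$\epsilon:=6\sqrt M\,e^{-R^2/64}$$
in absolute value for such $v$. A Taylor expansion of this difference at $v=0$, together with Pinsker's inequality $|\int f(p_G-p^*)|\le3\sqrt F$, gives
$$\Big|\sum_j\Big(\sum_{i\in J_j}\pi_i\bar\psi_j(v_i)-\alpha_j\bar\psi_j(0)\Big)+\sum_{i\in J_0}\pi_i\bar f(\mu_i)\Big|\le3\sqrt F+\epsilon\mathcal E.\tag{7}$$
We make three choices of the $\psi_j$.

*First choice.* Take $\psi_j(x)=1-(1+1/d)^{d/2}e^{-\|x\|^2/(2d)}$. Then
$$\bar\psi_j(v)=1-e^{-\|v\|^2/(2d+2)}\ge\frac{\min\{1,\|v\|^2\}}{5d},\qquad \bar\psi_j(0)=0 .$$
Let $\mu$ be at distance $s>1$ from the nearest center. If $s\le R/4$, then $\bar f(\mu)\ge1/(5d)-\epsilon$.

Suppose instead that $s>R/4$, and let $\xi$ be standard Gaussian. Outside an event of probability $Me^{-R^2/512}$, we have $\langle\xi,\mu-\theta_j\rangle\ge-\|\mu-\theta_j\|^2/4$ for all $j$. Then $\|\mu+\xi-\theta_j\|^2\ge\|\xi\|^2+s^2/2$ for all $j$. Hence
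$$\bar f(\mu)\ge1-e^{-s^2/(4d)}-2Me^{-R^2/512}.$$
In both cases $\bar f(\mu)\ge1/(10d)$. So (7) gives $S\le10d(3\sqrt F+\epsilon\mathcal E)$.

*Second choice.* Take the $\psi_j$ to be constants $\pm1$ with suitable signs. Then (7) bounds the second sum in $\mathcal E$ by $3\sqrt F+\epsilon\mathcal E+2S$.

*Third choice.* Take $\psi_j(x)=\sqrt e\,\sin\langle u_j,x\rangle$ for suitable unit vectors $u_j$. Then $\bar\psi_j(v)=\sin\langle u_j,v\rangle$ differs from $\langle u_j,v\rangle$ by at most $\|v\|^2$ when $\|v\|\le1$. So (7) bounds the third sum in $\mathcal E$ by $3\sqrt F+\epsilon\mathcal E+3S$.

Together these give $\mathcal E\le Cd(\sqrt F+\epsilon\mathcal E)$. The separation assumption makes $Cd\epsilon\le\frac12$, which finishes the proof. ∎

### A.2 Proof of Lemma 4.5

We construct a perturbation of the parameters that moves $p=p_G$ almost exactly toward $p^*$. We then show that EM gains at least what this perturbation promises.

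Put $r=c_1\sqrt\kappa/d$ for a small constant $c_1$. By Lemma 4.4, we may choose $F_0$ so that $\mathcal E\le\kappa r^4$. Let $I_j=\{i:\|\mu_i-\theta_j\|\le r\}$, let $I_0$ contain the remaining indices, and let $\Pi_j$ be the total weight of $I_j$. For $j\ge1$ and $i\in I_j$, put
$$v_i=\mu_i-\theta_j,\qquad q_i=\frac{\pi_i}{\Pi_j},\qquad\bar v_j=\sum_{i\in I_j}q_iv_i,\qquad s_j^2=\sum_{i\in I_j}q_i\|v_i\|^2 .$$
The definition of $\mathcal E$ gives $\Pi_0+\sum_{j\ge1}|\Pi_j-\alpha_j|\le2\mathcal E/r^2\le\kappa/2$. Hence $\Pi_j/\alpha_j\in[\frac12,\frac32]$, and
$$\sum_j\alpha_js_j^2\le2\mathcal E,\qquad\sum_j\alpha_j\|\bar v_j\|\le\frac{2\mathcal E}r,\qquad s_j\le\sqrt{2\mathcal E/\kappa}\le\sqrt2\,r^2.\tag{8}$$

**A Hilbert space bound.** Let $\mathcal H$ be the space with norm $\|f\|_{\mathcal H}^2=\int f^2/p$, and put $\Phi(\mu)=\phi(\cdot-\mu)$. Jensen's inequality over $I_j$ gives
$$p\ge\Pi_je^{-s_j^2/2}\,\Phi(\theta_j+\bar v_j)\ge\tfrac\kappa4\,\Phi(\theta_j+\bar v_j).$$
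For any $\mu$ and $\nu$, we have $\Phi(\mu)^2/\Phi(\nu)=e^{\|\mu-\nu\|^2}\Phi(2\mu-\nu)$. Derivatives of $\Phi$ in unit directions multiply $\Phi$ by Hermite polynomials in those directions. It follows that, on the ball $\|\mu-\theta_j\|\le r$, the map $\Phi$ and its derivatives of order at most three have $\mathcal H$-norm at most $C\kappa^{-1/2}$. In particular $\chi=\|p^*-p\|_{\mathcal H}$ is finite. Also $F\le\chi^2$, since $\chi^2$ is the chi-square divergence.

**The perturbation.** Define
$$(c_i,u_i)=\Big(\frac{\alpha_j}{\Pi_j}-1,\ -\frac{\alpha_j}{2\Pi_j}(v_i+\bar v_j)\Big)\ \text{ for }i\in I_j,\qquad(c_i,u_i)=(-1,0)\ \text{ for }i\in I_0 .$$
Then $|c_i|\le1$, $\|u_i\|\le1$ and $\sum_i\pi_ic_i=0$. Put $\dot p=\sum_i\pi_i\big(c_i\Phi(\mu_i)+\langle u_i,\nabla\Phi(\mu_i)\rangle\big)$. We have
$$\dot p-(p^*-p)=\sum_j\alpha_j\sum_{i\in I_j}q_i\Big(\Phi(\mu_i)-\tfrac12\langle v_i+\bar v_j,\nabla\Phi(\mu_i)\rangle-\Phi(\theta_j)\Big).$$
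Expand at $\theta_j$. The quadratic terms in $\Phi(\mu_i)-\frac12\langle v_i,\nabla\Phi(\mu_i)\rangle$ cancel. The linear terms add up to $\frac12\langle v_i-\bar v_j,\nabla\Phi(\theta_j)\rangle$, which averages to zero over $I_j$. By (8) and Lemma 4.4,
$$\|\dot p-(p^*-p)\|_{\mathcal H}\le\frac C{\sqrt\kappa}\sum_j\alpha_j\big(rs_j^2+\|\bar v_j\|s_j\big)\le\frac{Cr\mathcal E}{\sqrt\kappa}\le Cc_1\chi\le\frac\chi2 .$$

Let $f=\dot p/p=\sum_iw_i(c_i+\langle u_i,x-\mu_i\rangle)$. Since $\int\dot p=0$,
$$\mathbb Ef=\langle\dot p,p^*-p\rangle_{\mathcal H}\ge\chi^2/2,\qquad\Big(\int f^2p\Big)^{1/2}=\|\dot p\|_{\mathcal H}\le\tfrac32\chi .$$
Because $\chi\ge\sqrt F\ge12\tau$, (S3) gives $\hat{\mathbb E}f\ge\chi^2/4\ge F/4$.

**Comparison with EM.** Put $\Delta=e(G)-e(G^+)$ and $d_i=\sqrt{\pi_i^+}-\sqrt{\pi_i}$. The usual EM minorization gives
$$\Delta\ge\sum_i\pi_i^+\log\frac{\pi_i^+}{\pi_i}+\frac12\sum_i\pi_i^+\|\mu_i^+-\mu_i\|^2\ge\sum_id_i^2+\frac12\sum_i\pi_i^+\|\mu_i^+-\mu_i\|^2 .$$
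The update rule gives
$$\hat{\mathbb E}f=\sum_ic_i(\pi_i^+-\pi_i)+\sum_i\pi_i^+\langle u_i,\mu_i^+-\mu_i\rangle .$$
Use $\pi_i^+-\pi_i=2\sqrt{\pi_i}\,d_i+d_i^2$, the bound $\pi_i^+\le2\pi_i+2d_i^2$, and Cauchy–Schwarz. This yields $\hat{\mathbb E}f\le C(\Delta+\sqrt{\Delta N})$, where
$$N=\sum_i\pi_i(c_i^2+\|u_i\|^2)\le\frac{C\mathcal E}{r^2}\le\frac{Cd^3\sqrt F}\kappa .$$
Since $\hat{\mathbb E}f\ge F/4$ and $F\le1$, we conclude that $\Delta\ge c\kappa d^{-3}F^{3/2}$. ∎

## Appendix B: Proof of Lemma 4.2

Translate so that $\theta_1=0$, and let $U$ be the ball of radius $\rho$ about the origin. Gaussian concentration gives $\mathbb P(X\notin U)\le\delta/n$ and $\mathbb E(\|X\|-\rho)_+\le1/n$. With probability at least $1-\delta$, all observations, and hence all the means under consideration, lie in $U$.

We use two standard results.

1. If membership in a parametric family of sets is decided from $k$ real parameters by at most $m$ arithmetic operations, comparisons and exponentials, then the family has VC dimension $O(m^2k^2)$ [1, Theorem 8.14].
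2. For a family of VC dimension $\mathsf v$, put $\epsilon_0^2=(\mathsf v\log(en)+\log(8/\delta))/n$. With probability at least $1-\delta$, every set $A$ in the family satisfies $|\hat{\mathbb P}A-\mathbb PA|\le C(\epsilon_0\sqrt{\mathbb PA}+\epsilon_0^2)$. This follows from the relative deviation bounds in [3, Theorem 5.1].

Apply them to the sets
$$U\cap\Big\{x:\sum_{i\le2K}(a_i+\langle b_i,x\rangle)e^{\langle\nu_i,x\rangle}>0\Big\},$$
for which we may take $\mathsf v=C(Kd)^4$. The family contains $U\cap\{f>s\}$ and $U\cap\{f<s\}$ for all $s$, whenever $f$ is $w_i$, $w_i\langle u,x-\theta_j\rangle$, $\log(p^*/p_G)$, or a function as in (S3).

Suppose such an $f$ satisfies $|f(x)|\le\Lambda\max\{1,\|x\|/\rho\}$. For $A_s=U\cap\{\pm f>s\}$, Cauchy–Schwarz gives
$$\int_0^\Lambda\sqrt{\mathbb PA_s}\,ds\le\epsilon_0\Lambda+\sqrt{\log(1/\epsilon_0)}\ \|f\mathbf 1_U\|_{L^2(p^*)} .$$
Integrate the deviation bound over $s$, and use $\mathbb E|f|\mathbf 1_{U^c}\le2\Lambda/n$. We obtain
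$$|(\hat{\mathbb E}-\mathbb E)f|\le\epsilon_1\|f\mathbf 1_U\|_{L^2(p^*)}+\epsilon_1^2\Lambda,\qquad\epsilon_1=\frac{C(Kd)^2\log(n/\delta)}{\sqrt n}.\tag{9}$$

Taking $\Lambda=2\rho$ and a supremum over unit vectors $u$ gives (S1).

For (S2), take $f=\log(p^*/p_G)$ and $\Lambda=3\rho^2$. On $U$ we have $|f|\le C\Lambda\,|\sqrt{p_G/p^*}-1|$. Since $\int(\sqrt{p_G}-\sqrt{p^*})^2\le F$, it follows that $\|f\mathbf 1_U\|_{L^2(p^*)}\le C\Lambda\sqrt F$. Then (9) gives $|e-F|\le\tau\sqrt F+\tau^2$, which implies (S2).

For (S3), take $\Lambda=3\rho$. The triangle inequality gives $\|f\mathbf 1_U\|_{L^2(p^*)}\le(\int f^2p_G)^{1/2}+\Lambda\sqrt F$, and (9) finishes the proof. ∎
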